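\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\ep{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\V{{\cal V}}
\def\D{{\cal D}}
\def\A{{\cal A}}
\begin{document}

\title{{\large\bf Sharp asymptotics of Steklov eigenvalues\\
for convex domains and for domains of bounded rotation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\it\small We find, up to $o(1)$, the Steklov eigenvalues of an arbitrary
bounded convex planar domain and, more generally, of a Jordan domain of
bounded rotation without cusps. They approach the eigenvalues of a
one-dimensional problem with non-separated boundary conditions whose
coefficient is built from the curvature measure. It follows that the
remainder in the Weyl law is bounded and has a universal mean value. For
convex $C^1$-domains the classical asymptotics of the smooth case holds if and
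only if the Fourier coefficients of the curvature tend to zero.}
\end{abstract}

\section*{Introduction}

Let $\Omega$ be a bounded simply connected planar domain with Lipschitz
boundary $\Gamma$ of length $L$. The Steklov problem
$$\Delta U=0\quad\mbox{in}\ \ \Omega,\qquad
\frac{\partial U}{\partial n}=\lambda U\quad\mbox{on}\ \ \Gamma\eqno(0.1)$$
has a discrete spectrum $0=\lambda_1<\lambda_2\le\dots$; see the surveys
\cite{GP}, \cite{CGGS}. If $\Gamma$ is infinitely smooth then
$$\lambda_{2k}=\frac{2\pi k}L+o(1),\qquad
\lambda_{2k+1}=\frac{2\pi k}L+o(1),\eqno(0.2)$$
and the remainders in fact decay faster than any power \cite{Ro}, \cite{Ed}.
For a Lipschitz boundary one has the leading term $\lambda_m\sim\pi m/L$, see
\cite{Ag}, \cite{KLP}. The problem of sharpening this relation in the presence
of singularities is discussed in \cite[\S3]{GP}.

A bounded remainder was obtained in \cite{GKLP} for $C^{2,\alpha}$-boundaries
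and in \cite{LPPS1} for convex polygons. For curvilinear polygons with angles
less than $\pi$, Levitin, Parnovski, Polterovich and Sher \cite{LPPS2} found
$\lambda_m$ up to a power error in terms of the spectrum of a quantum graph.
The extension to angles in $(0,2\pi)$, asked for in
\cite[Open Question 8.11]{CGGS}, was recently given by Galkowski, Malagutti and
Wang \cite{GMW}. They compare (0.1) with a Dirac operator on a graph and settle
the enumeration of eigenvalues by a deformation.

In these works the boundary has finitely many singular points and is smooth
between them. A convex curve may have a dense set of corners, and its curvature
may have a singular continuous part. As far as we know, nothing beyond the
leading term has been established for a general convex domain. Here we solve
the problem for all domains of bounded rotation without cusps, a class which
contains all bounded convex domains. We prove that
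$$\lambda_m=\sigma_m+o(1),\eqno(0.3)$$
where $\sigma_m^2$ are the eigenvalues of an explicit Sturm--Liouville problem
on $\Gamma$. Consequently,
$$\lambda_m=\frac{\pi m}L+O(1),\qquad
\lim_{m\to\infty}\frac1m\sum_{k=1}^m
\Big(\lambda_k-\frac{\pi(k-\frac12)}L\Big)=0.\eqno(0.4)$$
We also describe all convex $C^1$-domains for which (0.2) holds.\medskip

The guiding idea comes from the paper of Nazarov \cite{Na} on ordinary
differential operators with non-separated boundary conditions. The second
terms of the eigenvalue asymptotics there are complicated, but {\bf their sum}
is not: the coefficients of the problem cancel in the ratio of the extreme
terms of the characteristic determinant. The integer left undetermined by this
calculation is then found by continuity, from a known case. We use both steps.
The cancellation appears in Theorem 2.1, where the two phases produced by a
corner add up to $\pi/2$ for every angle, and it leads to the second relation
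in (0.4). The continuity argument gives the enumeration in (0.3). The main new
tool is an exact first order equation for a boundary layer average of an
eigenfunction, see (3.8). The curvature enters it only as a measure.\medskip

Section 1 is devoted to the one-dimensional problem. In Section 2 we describe
all bounded solutions in a sector. In Section 3 we show that Steklov
eigenfunctions generate approximate eigenfunctions of the one-dimensional
problem. The asymptotics (0.3) and its corollaries are proved in
Section 4.\medskip

We use the following notation. The curve $\Gamma$ is positively oriented and is
parametrized by arc length, $z=z(s)\in\mathbb C$, $s\in\mathbb R/L\mathbb Z$.
We call $\Omega$ {\bf admissible} if $\Gamma$ is a Jordan curve, $z'$ has
bounded variation, and $z'(s+0)\ne-z'(s-0)$ for all $s$. Such a domain is
Lipschitz. We write $z'=e^{i\vartheta}$, where $\vartheta$ is right continuous
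and has jumps $\varkappa_j\in(-\pi,\pi)$ at points $s_j$, the corners. The
{\bf curvature measure} is
$$\kappa=d\vartheta=\kappa_c+\sum_j\varkappa_j\delta_{s_j},$$
where $\kappa_c$ has no atoms. The interior angle at $s_j$ is
$\alpha_j=\pi-\varkappa_j$. Every bounded convex domain is admissible, with
$\kappa\ge0$. The letters $C$, $c$ denote various positive constants.

A measure $\kappa$ on the circle is a {\bf Rajchman measure} if its Fourier
coefficients tend to zero. In this case $\int_0^Lfe^{i\xi s}d\kappa\to0$ as
real $\xi\to\infty$, uniformly for $f$ in a compact subset of $L_1(|\kappa|)$.
In particular, a measure absolutely continuous with respect to $|\kappa|$ is
again a Rajchman measure; see \cite{Ly}.

We also need a standard regularity estimate.\medskip

{\bf Lemma 0.1}. {\it Let $U$ be a real eigenfunction of (0.1) with
$\lambda\ge1$, and let $F$ be holomorphic in $\Omega$, $\Re F=U$. Then $F$ is
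continuous in $\overline\Omega$. Put $F(z(s))=u(s)+iv(s)$ and $M=\max|u|$. Then
$$v'=\lambda u,\qquad |F'|\le CM\,d^{-1}\min\{1,(\lambda d)^\beta\},\eqno(0.5)$$
where $d$ is the distance to $\Gamma$. The constants $C$ and
$\beta\in(0,\frac18)$ depend only on the Lipschitz character of
$\Omega$.}\medskip

\noindent{\bf Proof}. Flatten the boundary by a bi-Lipschitz map and extend $U$
evenly. We obtain a uniformly elliptic equation in divergence form. Its
right-hand side is the divergence of a field of size $\lambda|u|$, which belongs
to all $L_q$, $q<\infty$, by the trace theorem. By \cite[Theorem 8.24]{GT}, $U$
is continuous in $\overline\Omega$, so $|U|\le M$. The same theorem on the scale
$1/\lambda$ gives $|U(z_1)-U(z_2)|\le CM(\lambda|z_1-z_2|)^\beta$. Now the
interior gradient estimate gives the bound for $F'$. Integration along
non-tangential paths shows that $F$ satisfies the same H\"older estimate as
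$U$. Finally, $v'=\lambda u$ is the weak form of the boundary condition combined
with the Cauchy--Riemann equations.\hfill$\square$

\section{A boundary value problem on the contour}

Fix a finite set $\V_0\subset\mathbb R/L\mathbb Z$ containing $0$ and all
corners with $|\varkappa_j|>\pi/4$. A point of $\V_0$ which is not a corner is
regarded as a corner with $\alpha_j=\pi$. The components of the complement of
$\V_0$ are called {\bf edges}. Put $\tau_j=\pi^2/(4\alpha_j)$. On an edge
starting at $s_0$ we define
$$a(s)=\exp\Big(\frac12\,\kappa_c((s_0,s])\Big)
\prod_{s_0<s_j\le s}\tan\tau_j.\eqno(1.1)$$
Inside the edges $\tau_j\in[\frac\pi5,\frac\pi3]$ and
$\log\tan\tau_j=\frac12\varkappa_j+O(\varkappa_j^2)$, so $\log a$ has bounded
variation. For $s_j\in\V_0$ consider the conditions
$$\sin\tau_j\;p(s_j+0)=\cos\tau_j\;p(s_j-0),\qquad
\cos\tau_j\;q(s_j+0)=\sin\tau_j\;q(s_j-0).\eqno(1.2)$$
Let $\A p=-(ap)'/a$ be the operator in $L_2(\Gamma)$ defined on functions $p$
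such that $ap\in W_2^1$ on each edge and the first condition (1.2) holds. Its
adjoint is $\A^*q=a(q/a)'$ with the second condition (1.2). We denote by
$$0\le\sigma_1\le\sigma_2\le\dots$$
the eigenvalues of $(\A^*\A)^{1/2}$. At the corners inside the edges (1.2) holds
automatically, so $\sigma_m$ do not depend on the choice of $\V_0$. For a
polygon with straight sides they are the quasi-eigenvalues of \cite{LPPS2}.

We regard $L_2(\Gamma;\mathbb C)$ as a real Hilbert space and introduce the
self-adjoint operator
$$\D(p+iq)=\A^*q+i\A p.$$
Its positive eigenvalues are the positive $\sigma_m$, with the same
multiplicities.

For $\Psi=p+iq$ the equation $\D\Psi=\sigma\Psi$ means that
$d\Psi=i\sigma\Psi\,ds-\frac12\overline\Psi\,d\kappa_c$ apart from the jumps
$$\Psi(s_j+0)=\frac{\Psi(s_j-0)+\cos2\tau_j\;\overline\Psi(s_j-0)}
{\sin2\tau_j}.$$
Thus, on an edge $\Psi=e^{i\sigma s}\psi$, where
$$\psi(s)=\psi(s_0+0)+\int\limits_{(s_0,s]}\Big(\psi(t-0)\,d\nu_1(t)
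+e^{-2i\sigma t}\,\overline\psi(t-0)\,d\nu_2(t)\Big),\eqno(1.3)$$
$$\nu_1=\sum_j\Big(\frac1{\sin2\tau_j}-1\Big)\delta_{s_j},\qquad
\nu_2=-\frac12\,\kappa_c+\sum_j\cot2\tau_j\;\delta_{s_j}.$$
The atoms of $\nu_1$ and of $\nu_2+\frac12\kappa$ inside the edges are
$O(\varkappa_j^2)$. The Gronwall inequality, applied in both directions, gives
for all real $\sigma$
$$\sup|\psi|+{\rm Var}\,\psi\le C\inf|\psi|\qquad\mbox{on each edge}.
\eqno(1.4)$$
It also shows that a function satisfying (1.3) with a uniform error $\delta$
differs by at most $C\delta$ from the solution with the same initial value.
Here $C$ depends only on $|\kappa|(\Gamma)$.\medskip

{\bf Lemma 1.1}. {\it Suppose that $\log a$, the logarithm of the length
element, and the numbers $\tau_j$, $s_j\in\V_0$, are changed uniformly by at
most a small $\eta$. Then $\sigma_m$ changes by at most $C\eta(1+\sigma_m)$. The
constant depends only on $\sup|\log a|$ and on the length of the shortest
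edge.}\medskip

\noindent{\bf Proof}. In terms of $g=ap$ the Rayleigh quotient is
$\int a^{-2}g'^2/\int a^{-2}g^2$. The change of the weights multiplies it by
$1+O(\eta)$. Condition (1.2) says that the vector $(g(s_j+0),g(s_j-0))$ lies on
a given line, and this line turns through an angle $O(\eta)$. We rotate the
vector $(g(s_j+r),g(s_j-r))$ through an angle which has this value at $r=0$ and
decreases linearly to zero on a fixed short interval. This is a linear bijection
between the two form domains. It changes the square root $X$ of the quotient by
$O(\eta(1+X))$. The minimax principle completes the proof.\hfill$\square$
\medskip

{\bf Theorem 1.2}. {\it Let $N(\mu)=\#\{m:\sigma_m\le\mu\}$.}

{\bf 1}. {\it The function $r(\mu)=N(\mu)-L\mu/\pi$ is bounded on $[0,\infty)$
by a constant depending only on $|\kappa|(\Gamma)$ and $\#\V_0$.}

{\bf 2}. {\it As $m\to\infty$,}
$$\sigma_1+\dots+\sigma_m=\frac{\pi m^2}{2L}+o(m).\eqno(1.5)$$

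\noindent{\bf Proof}. {\bf 1}. Imposing the condition $p=0$ at the ends of all
edges changes $N$ by at most $\#\V_0$. On an edge of length $\ell$ take the
solution with $\sigma=\mu$ and $p(s_0+0)=0$. By (1.4), $\arg\Psi$ increases by
$\mu\ell+O(1)$. The continuous vector $(ap,q/a)$ lies in the same quadrant as
$(p,q)$ and rotates counterclockwise. So $ap$ has $\mu\ell/\pi+O(1)$ zeros, and
the statement follows from the Sturm oscillation theorem.\medskip

{\bf 2}. Let $T(w)$, $w\in\mathbb C$, be the monodromy matrix over $(0,L]$ of
the system $\A^*q=wp$, $\A p=wq$ in the variables $p\pm iq$. The passage through
a corner is given by the matrix
$\frac1{\sin2\tau_j}\left[\begin{smallmatrix}1&\cos2\tau_j\\
\cos2\tau_j&1\end{smallmatrix}\right]$. Hence the function
$$\Delta(w)=\big({\rm tr}\,T(w)-2\big)\prod_{s_j\in\V_0}\sin2\tau_j$$
extends continuously to all values of $\tau_j$, $s_j\in\V_0$. Iterating (1.3)
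we obtain
$$\Delta(w)=\int_{[-L,L]}e^{iwx}\,d\rho(x)$$
with a finite even measure $\rho$. The terms in which $p+iq$ and $p-iq$ are
interchanged at least once give measures carried by $(-L,L)$. Therefore the two
extreme coefficients coincide and do not vanish:
$$\rho(\{L\})=\rho(\{-L\})=\prod_{s_j\notin\V_0}\frac1{\sin2\tau_j}\,.
\eqno(1.6)$$

Suppose that $\sin2\tau_j\ne0$ for all $j$. Then (1.1) can be used on the whole
of $(0,L)$, and the equation for $g=ap$ is a regular self-adjoint
Sturm--Liouville problem with coupled boundary conditions. Its characteristic
function is ${\rm tr}\,T-2$. So the zeros of $\Delta$ in the variable $w^2$ are
the numbers $\sigma_m^2$, with their multiplicities \cite[Ch.~4]{Ze}. By Lemma
1.1 and the Hurwitz theorem this remains true for all $\tau_j$.

By (1.6), $e^{-Ly}\Delta(iy)$ has a nonzero limit as $y\to\infty$,
$|\arg y|\le\pi/4$. The Hadamard theorem and the Cauchy estimate now give, for
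real $y\to+\infty$,
$$\sum_m\frac{2y}{\sigma_m^2+y^2}=\frac d{dy}\log\Delta(iy)=L+o(y^{-1}).$$
The left-hand side equals $L+\frac4y\int_0^\infty r(yx)\,x(1+x^2)^{-2}dx$, so
the last integral tends to zero. The function $r$ is bounded, and
$$\int_0^\infty x^{1+it}(1+x^2)^{-2}dx=
\tfrac12\,\Gamma(1+\tfrac{it}2)\,\Gamma(1-\tfrac{it}2)\ne0,\qquad t\in\mathbb R.$$
Wiener's Tauberian theorem yields $\int_0^\mu r=o(\mu)$. Finally, for
$\mu=\pi m/L$ part {\bf 1} gives
$\sum_{k\le m}(\mu-\sigma_k)=\int_0^\mu N+O(1)$, and (1.5) follows.
\hfill$\square$\medskip

{\bf Theorem 1.3}. {\it Let $\kappa$ have no atoms. If $\kappa$ is a Rajchman
measure then
$$\sigma_{2k}=\frac{2\pi k}L+o(1),\qquad\sigma_{2k+1}=\frac{2\pi k}L+o(1).
\eqno(1.7)$$
For $\kappa\ge0$ the converse is also true.}\medskip

\noindent{\bf Proof}. Take $\V_0=\{0\}$. Let $\kappa$ be a Rajchman measure.
Then $\int_0^se^{-2i\sigma t}d\kappa\to0$ uniformly in $s$. Integrating by parts
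in (1.3) and using (1.4) we get $\psi(L)=\psi(0)+o(|\psi(0)|)$. So the large
eigenvalues lie at distance $o(1)$ from $\frac{2\pi}L\mathbb Z$. This holds
uniformly for the measures $\theta\kappa$, $0\le\theta\le1$. The eigenvalues are
continuous in $\theta$, and for $\theta=0$ the relations (1.7) hold without
remainders. This proves (1.7).

Conversely, assume (1.7) and put $\mu_k=2\pi k/L$. Take orthonormal
eigenfunctions of $\D$ corresponding to $\sigma_{2k}$ and $\sigma_{2k+1}$. They
differ uniformly by $o(1)$ from the solutions with $\sigma=\mu_k$ and the same
initial values. By (1.4) these initial values are bounded and uniformly linearly
independent. Hence $T(\mu_k)\to I$. Iterating (1.3), we find that the
coefficient of $\overline\psi(0)$ in $\psi(L)$ equals
$$-\sum_{n\ \rm odd}2^{-n}\!\!\!\int\limits_{0<t_1<\dots<t_n<L}\!\!\!
e^{-2i\sigma(t_1-t_2+\dots+t_n)}\,d\kappa(t_1)\dots d\kappa(t_n)
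=-\int_0^Le^{-2i\sigma x}\,d\rho_1(x).$$
If $\kappa\ge0$ then $\rho_1\ge\kappa/2$. The Fourier coefficients of $\rho_1$
with even indices tend to zero, so the sum of $\rho_1$ and its shift by $L/2$ is
a Rajchman measure. This sum majorizes $\kappa/2$, and the statement follows.
\hfill$\square$

\section{The sector problem and the sum of phases}

Let ${\cal S}_\alpha=\{\zeta:0<\arg\zeta<\alpha\}$, $0<\alpha<2\pi$. We
parametrize its boundary by $\zeta=s$ for $s\ge0$ and by $\zeta=|s|e^{i\alpha}$
for $s<0$, and put $\tau=\pi^2/(4\alpha)$. The phases in the next theorem go
back to the sloping beach solutions of Peters \cite{Pe}, see also \cite{LPPS1}.
We need to know that there are no other bounded solutions.\medskip

{\bf Theorem 2.1}. {\it Let $F$ be holomorphic in ${\cal S}_\alpha$ and
continuous in its closure. Suppose that $\Re F$ is bounded and (0.5) holds with
$\lambda=1$. Then there are real $A$ and $B$ such that, for $\pm s>0$,
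$$u(s)=\Re\big(e^{-i\pi/4}\Psi^\pm e^{is}\big)+
O\big((|A|+|B|)(1+|s|)^{-1/2}\big),\eqno(2.1)$$
$$\Psi^+=(A+B)\cos\tau+i(A-B)\sin\tau,\qquad
\Psi^-=(A+B)\sin\tau+i(A-B)\cos\tau.\eqno(2.2)$$
The constant in (2.1) is uniform for $\alpha$ in a compact subset of $(0,2\pi)$.
If $\alpha=\pi$ then $F=e^{-i\pi/4}\Psi^+e^{i\zeta}+i\cdot{\rm const}$ with a
real constant.}\medskip

{\bf Remark 1}. The pairs (2.2) are exactly the pairs of one-sided values of
$p+iq$ allowed by (1.2). Also, $|\Psi^+|^2+|\Psi^-|^2=2(A^2+B^2)$.\medskip

\noindent{\bf Proof}. We may assume that $v(0)=0$. The function
$F^*(\zeta)=\overline{F(e^{i\alpha}\overline\zeta)}$ satisfies the same
assumptions, with $u(-s)$ in place of $u(s)$. So it suffices to treat the even
case $F^*=F$ and the odd case $F^*=-F$. In the latter $u(0)=0$.

By (0.5), $F(\zeta)-F(0)$ is $O(|\zeta|^\beta)$ at the origin and
$O(\log|\zeta|)$ at infinity. Hence the Mellin transforms
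$$\widehat u(w)=\int_0^\infty(u(s)-u(0))s^{w-1}ds,\qquad
\widehat v(w)=\int_0^\infty v(s)s^{w-1}ds$$
converge absolutely for $-\beta<\Re w<0$. Turning the ray of integration of
$(F(\zeta)-F(0))\zeta^{w-1}$ through the angle $\alpha$ we obtain
$\pm(\widehat u-i\widehat v)=e^{-i\alpha w}(\widehat u+i\widehat v)$, with the
plus sign in the even case. Thus $\widehat v=\widehat u\tan\frac{\alpha w}2$ in
the even case and $\widehat v=-\widehat u\cot\frac{\alpha w}2$ in the odd one.

Since $v'=u$, we have
$$\widehat u(w)=\int_0^1(u-u(0))s^{w-1}ds+\frac{u(0)}w-v(1)
-(w-1)\int_1^\infty vs^{w-2}ds.$$
This formula continues $\widehat u$ to the strip $-\beta<\Re w<1$, with at most
a simple pole at zero and with polynomial growth in closed substrips. For
$0<\Re w<1$ it gives $\widehat u(w)=-(w-1)\widehat v(w-1)$. Therefore, for
$-\beta<\Re w<0$,
$$\widehat u(w+1)=-w\tan\tfrac{\alpha w}2\;\widehat u(w)\quad\mbox{(even)},\qquad
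\widehat u(w+1)=w\cot\tfrac{\alpha w}2\;\widehat u(w)\quad\mbox{(odd)}.
\eqno(2.3)$$

The product of the two multipliers in (2.3) does not depend on $\alpha$. So a
single function solves both equations. Namely, let
$$f(w)=\log\frac{\tan(\alpha w/2)}{\tan(\pi w/2)},\qquad |\Re w|<\frac12,$$
where the branch is real on the imaginary axis. This function is holomorphic and
decays exponentially as $|\Im w|\to\infty$. Put
$$\log E(w)=\frac1{2i}\int\limits_{\Re\xi=b}f(\xi)\cot\pi(\xi-w)\,d\xi,
\qquad b<\Re w<b+1,\quad|b|\le\frac14.$$
This defines a holomorphic function $E$ without zeros in
$-\frac14<\Re w<\frac54$. The residue theorem gives $E(w+1)=e^{f(w)}E(w)$. Since
$\int_0^\infty\log\tanh x\,dx=-\pi^2/8$, we have in closed substrips, as
$\Im w\to\pm\infty$,
$$\log E(w)=\pm i\chi+O(e^{-c|\Im w|}),\qquad
\chi=\frac12\int_{\mathbb R}f(it)\,dt=\frac\pi4-\tau.\eqno(2.4)$$
The functions
$$M_e(w)=\Gamma(w)\cos\tfrac{\pi w}2\cdot E(w),\qquad
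M_o(w)=\Gamma(w)\sin\tfrac{\pi w}2\cdot E(w)^{-1}$$
satisfy the first and the second equation (2.3), respectively. They have no
zeros in $-\beta<\Re w<1$, the function $M_e$ has a pole at zero, and
$|M_{e,o}|\asymp|\Im w|^{\Re w-1/2}$ at infinity. So $\widehat u/M_e$
(respectively, $\widehat u/M_o$) extends to an entire function of period one and
of polynomial growth. It is therefore a constant $A$ (respectively, $B$).

The Mellin transform of $\cos(s-\chi)$, in the same sense, is
$\Gamma(w)\cos(\frac{\pi w}2-\chi)$. By (2.4) it differs from $M_e$ by a
function which decays exponentially along vertical lines. We invert this
difference on the line $\Re w=-\beta/2$. Then we move the line to
$\Re w=-\frac18$ for $s\le1$ and to $\Re w=\frac12$ for $s>1$. In the second
case the residue at zero cancels the constant term. The odd case is the same,
with $\Gamma(w)\sin(\frac{\pi w}2+\chi)$. Adding the two cases we obtain
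$$u(s)=A\cos(|s|-\chi)+B\,{\rm sign}(s)\cos\Big(|s|-\big(\tfrac\pi2-\chi\big)\Big)
+O\big((|A|+|B|)(1+|s|)^{-1/2}\big).\eqno(2.5)$$
Since $u$ is real, so are $A$ and $B$, and (2.5) is equivalent to
(2.1)--(2.2).

If $\alpha=\pi$ then $E\equiv1$, and there is no remainder. The last statement
follows, since a bounded harmonic function in the half-plane is determined by
its boundary values.\hfill$\square$\medskip

{\bf Remark 2}. The function $E$ cancels in $M_eM_o$, and hence the two phases
in (2.5) add up to $\pi/2$. This is the analogue of \cite[Theorem 1.1]{Na}. It
is the reason why the conditions at a corner split into a condition on $p$ and
the adjoint condition on $q$.

\section{Approximation of eigenfunctions}

We need estimates which are uniform along a deformation of an admissible domain
$\Omega$ into a smooth one. Fix an even function
$\varphi\in C_0^\infty(-1,1)$, $\varphi\ge0$, $\int\varphi=1$, and put
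$$z_\theta(s)=(1-\theta)z(s)+\theta\int\varphi(x)z(s-\delta_1x)\,dx,\qquad
0\le\theta\le1.$$
There is $\delta_0>0$ such that for each $s$ one can find a unit vector $e$ with
$\Re(\overline ez'(t))\ge c$ for $|t-s|\le2\delta_0$. If $\delta_1\le\delta_0$
then the same inequality holds for $z'_\theta$ and $|t-s|\le\delta_0$. Hence, for
a sufficiently small $\delta_1$,
$$c\le|z'_\theta|\le1,\qquad|z_\theta(s)-z_\theta(t)|\ge c|s-t|.\eqno(3.1)$$
So the curves $z_\theta$ bound admissible domains $\Omega_\theta$. These domains
are uniformly Lipschitz, their angles lie in a compact subset of $(0,2\pi)$,
$\Omega_0=\Omega$, and $\Omega_1$ is smooth. In the common parameter $s$ their
curvature measures satisfy $|\kappa_\theta|\le{\mathfrak m}:=C(|\kappa|+ds)$.
For all $\theta$ we use the same set $\V_0$, consisting of $0$ and the atoms of
$\mathfrak m$ of mass greater than $\pi/4$.

The Steklov eigenvalues $\lambda_m(\theta)$ are continuous in $\theta$. Indeed,
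the map $z_\theta(s)\mapsto z_{\theta'}(s)-z_\theta(s)$ has Lipschitz constant
$O(|\theta-\theta'|)$ by (3.1). Extend it to the plane with the same constant
and add the identity. We obtain an almost isometric homeomorphism of
$\Omega_\theta$ onto $\Omega_{\theta'}$, and the minimax principle applies.

Further, $\log|z'_\theta|$, the tangent angle $\vartheta_\theta$ and its jumps
are Lipschitz in $\theta$, uniformly in $s$. So is
$$\log a_\theta(s)=\tfrac12(\vartheta_\theta(s)-\vartheta_\theta(s_0))+
\sum_{s_0<s_j\le s}\big(\log\tan\tau_j-\tfrac12\varkappa_j\big),$$
because the $\theta$-derivative of the $j$-th summand is $O(|\varkappa_j|)$.
Lemma 1.1 gives
$$|\sigma_m(\theta')-\sigma_m(\theta)|\le C(1+\sigma_m(\theta))|\theta'-\theta|.
\eqno(3.2)$$

In the rest of this section we omit the index $\theta$, and $s$ is the arc
length on the curve under consideration. All constants are independent of
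$\theta$. Norms and scalar products are those of $L_2(\Gamma)$.\medskip

{\bf Theorem 3.1}. {\it For every $\delta>0$ there is $\Lambda$ with the
following property. For any $\theta$, to the trace $u$ of every real Steklov
eigenfunction with $\|u\|=1$ and $\lambda\ge\Lambda$ one can assign
$\Psi_u\in{\rm Dom}\,\D$ so that
$$\|(\D-\lambda)\Psi_u\|\le\delta,\qquad
|\langle\Psi_u,\Psi_{\widetilde u}\rangle-\langle u,\widetilde u\rangle|
\le\delta\eqno(3.3)$$
for any two such eigenfunctions $u$, $\widetilde u$, equal or not. Moreover,
$\max|u|\le C$.}\medskip

\noindent{\bf Proof}. Until the last step we normalize the eigenfunction by
$\max|u|=1$. Let $F$ be as in Lemma 0.1.\medskip

{\bf 1}. {\it Blow-up.} Consider a sequence of eigenfunctions, possibly for
different $\theta$, with $\lambda\to\infty$, and a sequence of boundary points
$t$. Suppose that the interior angles at $t$ tend to $\alpha$ and
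$$|\kappa|(\{s:0<|s-t|<R/\lambda\})\to0\qquad\mbox{for every}\ \ R.\eqno(3.4)$$
In the variable $\zeta=\lambda(z-z(t))/z'(t)$ the curves converge locally
uniformly to $\partial{\cal S}_\alpha$. By (3.1) their remote parts leave every
compact set. The functions $F-iv(t)$ are uniformly H\"older continuous in
$\zeta$. Hence a subsequence converges to a function satisfying the assumptions
of Theorem 2.1. The convergence is locally uniform up to the boundary, and the
derivatives converge inside the sector.\medskip

{\bf 2}. {\it The amplitude.} Let $\ep>0$ be small. Denote by $\V$ the union of
$\V_0$ and the set of atoms of $\mathfrak m$ of mass at least $\ep/2$, and put
$n=\#\V$. Since $\mathfrak m$ is finite, $n\ep\to0$ as $\ep\to0$. Choose
$r_\ep\in(0,1)$ such that $|\kappa|(I\setminus\V)\le\ep$ for every arc $I$ of
length $2r_\ep$. Let $d(s)$ be the distance from $s$ to $\V$ along the curve, and
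$$h(s)=K^{-1}\min\{d(s),r_\ep\},$$
where $K\ge3$ is so large that $|z(s)-z(t)|\ge3|s-t|/K$.

We extend the parametrization in the manner of Beurling--Ahlfors and Dyn'kin
\cite{Dy}:
$$Z(s,y)=\int\varphi(x)\big(z(s-yx)+iy\,z'(s-yx)\big)\,dx.$$
Let $0<y\le h(s)$. On the arc $|t-s|<Ky$ the tangent angle varies by at most
$\ep$, and the rest of $\Gamma$ is at distance at least $3y$ from $z(s)$. Since
$Z=z(s)+iyz'(s)+O(\ep y)$, we have $Z\in\Omega$ and
${\rm dist}(Z,\Gamma)\asymp y$. The derivatives $Z_s$, $Z_y$ are bounded, and
direct differentiation gives
$$Z_s+iZ_y=\int\omega\Big(\frac{s-t}y\Big)\,dz'(t),\qquad
\omega=(i+x)\varphi+i\varphi_1,$$
where $\varphi_1\in C_0^\infty(-1,1)$, $\varphi_1'=-x\varphi$. Integrating the
term with $\varphi_1$ by parts we find
$$\int\frac{\omega(x)\,dx}{(1-ix)^2}=\int\frac{(i+x)\varphi(x)\,dx}{1-ix}=i.
\eqno(3.5)$$

Put $G(s,y)=F(Z(s,y))-iv(s)$. By (0.5),
$$|F'(Z)|\le Cy^{-1}\min\{1,(\lambda y)^\beta\},\qquad
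|G|\le C(1+\lambda y).\eqno(3.6)$$
We define the {\bf amplitude}
$$Y(s)=2\lambda e^{i\pi/4}\int_0^{h(s)}\overline{G(s,y)}\,e^{-\lambda y}\,dy.
\eqno(3.7)$$
It is bounded by (3.6). We have $G(s,0)=u(s)$ and
$G_s+iG_y=F'(Z)(Z_s+iZ_y)-i\lambda u$. Differentiate (3.7), which is legitimate
by (3.6), and integrate the term with $G_y$ by parts. The terms with $u$ cancel
up to $O(\lambda e^{-\lambda h})$, and we obtain
$$Y'=i\lambda Y+e^{i\pi/4}\,\overline S+
O\big(\lambda(1+\lambda h)e^{-\lambda h}\big),\eqno(3.8)$$
$$S(s)=2\lambda\int_0^{h(s)}e^{-\lambda y}F'(Z(s,y))
\int\omega\Big(\frac{s-t}y\Big)\,dz'(t)\,dy.$$

Near an almost flat point the amplitude determines $F$. Precisely, for all
$\delta'>0$ and $T>1$ there is $\eta>0$, independent of $\ep$, such that the
conditions
$$\lambda h(t)\ge1/\eta,\qquad
|\kappa|(\{s:\lambda|s-t|\le1/\eta\})\le\eta\eqno(3.9)$$
imply
$$\big|u(s)-\Re\big(e^{-i\pi/4}Y(t)e^{i\lambda(s-t)}\big)\big|\le\delta',
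\qquad\lambda|s-t|\le T;\eqno(3.10)$$
$$\big|F'(Z(s,y))z'(t)-i\lambda e^{-i\pi/4}Y(t)e^{i\lambda(s-t)-\lambda y}\big|
\le\delta'\lambda,\quad T^{-1}\le\lambda y\le T,\ \ |s-t|\le y.\eqno(3.11)$$
Indeed, otherwise take a sequence of counterexamples with $\eta\to0$ and apply
step {\bf 1} with $\alpha=\pi$. The limit function is
$b_0e^{i\zeta}+i\cdot{\rm const}$, and the rescaled $Z$ tends to $s+iy$.
Dominated convergence in (3.7) gives
$$e^{-i\pi/4}Y(t)\to2\int_0^\infty\big(\overline{b_0}e^{-y}+i\Im b_0\big)
e^{-y}dy=b_0.$$
This is a contradiction.\medskip

{\bf 3}. {\it The equation away from $\V$.} Let $R$ be large and
${\cal E}=\{s:d(s)\ge R/\lambda\}$. We pass to the limit in the following order:
$\lambda\to\infty$, then $R\to\infty$, then $\ep\to0$. We write $o_\ep(1)$ for a
quantity whose upper limit vanishes after the first two passages, and $o(1)$ if
it vanishes after all three. Uniformity in $\theta$, in the eigenfunction and in
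the points involved is always understood. Note that $n\cdot o_\ep(1)=o_\ep(1)$.

For any fixed $\eta$, the conditions (3.9) eventually hold at all $t\in\cal E$.
Put $b=e^{-i\lambda s}Y$, and let $[s',s'']\subset\cal E$. The integral of the
remainder in (3.8) over $\cal E$ is $o_\ep(1)$. Next,
$$\int_{s'}^{s''}e^{i\lambda s}S\,ds=\int J(t)\,dz'(t),\qquad
J(t)=2\lambda\int_{s'}^{s''}\!\!\int_0^{h(s)}e^{i\lambda s-\lambda y}F'(Z)\,
\omega\Big(\frac{s-t}y\Big)\,dy\,ds.$$
The integrand vanishes unless $|s-t|<y$, and by (3.6) it is
$O(y^{-1}e^{-\lambda y})$. So $J=0$ on $\V$, and
$|J(t)|\le C\exp(-\lambda\,{\rm dist}(t,[s',s'']))$.

Let $t\in[s',s'']$. The regions $\lambda y<1/T$ and $\lambda y>T$ contribute
$O(1/T)$ to $J(t)$, and in the remaining region we use (3.11). The restriction
$s\in[s',s'']$ matters only for $y>{\rm dist}(t,\{s',s''\})$. By (3.5),
$$2i\lambda^2\int_0^\infty\!\!\int_{\mathbb R}e^{2i\lambda(s-t)-2\lambda y}\,
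\omega\Big(\frac{s-t}y\Big)\,ds\,dy=\frac i2\int\frac{\omega(x)\,dx}{(1-ix)^2}
=-\frac12.$$
Since $T$ is arbitrary, we get
$$J(t)z'(t)=-\tfrac12e^{-i\pi/4}b(t)e^{2i\lambda t}+o(1)+
O\big(e^{-\lambda|t-s'|}+e^{-\lambda|t-s''|}\big).$$
Outside $\V$ we have $dz'=iz'(1+O(\ep))\,d\kappa$. Moreover,
$\int_{\Gamma\setminus\V}e^{-\lambda|t-s|}d|\kappa|(t)\le\ep+o_\ep(1)$ for every
$s$. Substituting all this into (3.8) we arrive at
$$b(s'')-b(s')=-\frac12\int\limits_{(s',s'']}e^{-2i\lambda t}\,\overline b(t)\,
d\kappa(t)+o(1)\,|\kappa|([s',s''])+O(\ep)+o_\ep(1).\eqno(3.12)$$

{\bf 4}. {\it The points of $\V$.} At $s_j\in\V$ condition (3.4) holds, because
$|\kappa_\theta|\le\mathfrak m$. Fix $R$ and apply step {\bf 1} and Theorem 2.1.
We conclude that there is a pair $\Psi_j^\pm$ of the form (2.2), with
$\tau=\tau_j$, such that (2.1) holds for $u(s_j+s/\lambda)$, $|s|\le R+2\pi$, up
to an additional error which vanishes as $\lambda\to\infty$. The numbers
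$\Psi_j^\pm$ are bounded, since $|u|\le1$.

For any $\eta$ and any fixed $\ep$, the conditions (3.9) hold at
$t=s_j\pm R/\lambda$ if $R$ and then $\lambda$ are large. Comparing (2.1) with
(3.10) over one period we obtain
$$Y(s_j\pm R/\lambda)=\Psi_j^\pm e^{\pm iR}+o_\ep(1).\eqno(3.13)$$
In addition, (2.1) and Remark 1 give
$$\max_{\lambda|s-s_j|\le R}|u(s)|\le C(|\Psi_j^+|+|\Psi_j^-|)+o_\ep(1).
\eqno(3.14)$$

{\bf 5}. {\it Construction of $\Psi_u$.} Extend $b$ from $\cal E$ by the
constant $e^{-i\lambda s_j}\Psi_j^-$ on $(s_j-R/\lambda,s_j)$ and by the
constant $e^{-i\lambda s_j}\Psi_j^+$ on $[s_j,s_j+R/\lambda)$. We claim that on
every edge $b$ satisfies (1.3) with $\sigma=\lambda$, up to a uniform error
$o(1)$.

On $\cal E$ the measures $\nu_1$ and $\nu_2+\frac12\kappa$ are majorized by
$C\ep|\kappa|$. So, by (3.12), the components of $\cal E$ contribute the total
error $o(1)+O(n\ep)=o(1)$. At the points of $\V\setminus\V_0$ the function $b$
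has exactly the required jumps, by Remark 1. Its jumps at $s_j\pm R/\lambda$ are
$o_\ep(1)$ by (3.13). Finally, the $|\kappa|$-measure of
$\Gamma\setminus({\cal E}\cup\V)$ is $o_\ep(1)$. This proves the claim.

On each edge let $\psi$ be the solution of (1.3) with the same initial value as
$b$, and put $\Psi=e^{i\lambda s}\psi$. Then $\sup|b-\psi|=o(1)$. By (3.10),
$u=\Re(e^{-i\pi/4}\Psi)+o(1)$ on $\cal E$. Together with (3.14) this gives
$1=\max|u|\le C\sup|\Psi|+o(1)$. As $b$ is bounded, (1.4) shows that
$\|\Psi\|\asymp1$. The length of $\Gamma\setminus\cal E$ is $o_\ep(1)$, and
therefore
$$\|u-\Re(e^{-i\pi/4}\Psi)\|=o(1).$$
Let $\widetilde u$, $\widetilde\lambda$, $\widetilde\Psi$ correspond to another
or to the same eigenfunction. By (1.4) and integration by parts,
$\int\Psi\widetilde\Psi\,ds=O(1/(\lambda+\widetilde\lambda))$. Hence
$$\langle u,\widetilde u\rangle=\tfrac12\langle\Psi,\widetilde\Psi\rangle+o(1).
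\eqno(3.15)$$
In particular, $\|u\|\asymp1=\max|u|$, which is the last statement of the
theorem.

At the beginning $s_j$ of an edge, $\Psi$ takes the value $\Psi_j^+$. At its end
$s_k$ it differs from $\Psi_k^-$ by $o(1)$. Let $\Psi_1$ be the solution of
$\D\Psi_1=\lambda\Psi_1$ on this edge with the terminal value
$\Psi_k^--\Psi(s_k-0)$. By (1.4), $\sup|\Psi_1|=o(1)$. Let $l$ increase linearly
from $0$ to $1$ along the edge. Then $\Psi+l\Psi_1$ satisfies (1.2), and
$$(\D-\lambda)(\Psi+l\Psi_1)=-il'\Psi_1=o(1).$$
We assign to $u/\|u\|$ the function $(\Psi+l\Psi_1)/(\sqrt2\,\|u\|)$. In view of
(3.15), the relations (3.3) hold once we choose $\ep$, then $R$, and then
$\Lambda$.\hfill$\square$

\section{Eigenvalue asymptotics}

By Theorem 1.2, there is $P\in\mathbb N$ such that, for all $\theta$, any closed
interval of unit length contains at most $P$ of the numbers $\sigma_m(\theta)$.
Let $0<g\le1/(6P)$. We call $\mu$ {\bf $g$-free} for $\theta$ if
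$|\mu-\sigma_m(\theta)|\ge g$ for all $m$. Every interval of length $3Pg$
contains a $g$-free point. Put
$$D_\theta(\mu)=\#\{m:\sigma_m(\theta)\le\mu\}-\#\{m:\lambda_m(\theta)\le\mu\}.$$

{\bf Lemma 4.1}. {\it There is $\Lambda(g)\ge1$ such that, for every $\theta$, no
$g$-free point $\mu\ge\Lambda(g)$ is a Steklov eigenvalue, and $D_\theta$ is
non-decreasing on the set of such points.}\medskip

\noindent{\bf Proof}. We use Theorem 3.1 with $\delta$ much smaller than $g/P$.
By (3.3), a large Steklov eigenvalue is at distance at most $2\delta$ from the
spectrum of $\D$. This gives the first statement.

Let $\mu<\mu'$ be large $g$-free points. Inserting intermediate points, we may
assume that $\mu'-\mu\le1$. Suppose that $(\mu,\mu')$ contains $k\le P$
eigenvalues of $\D$ and at least $k+1$ Steklov eigenvalues. Take $k+1$
corresponding orthonormal eigenfunctions $u_i$. The rest of the spectrum of $\D$
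is at distance at least $g$ from $(\mu,\mu')$. So $\Psi_{u_i}$ differs by at most
$\delta/g$ from its projection onto the spectral subspace of this interval. The
Gram matrix of the projections is close to the identity, which is impossible in
a space of dimension $k$.\hfill$\square$\medskip

{\bf Theorem 4.2}. {\it For every admissible domain, in particular for every
bounded convex domain,}
$$\lambda_m-\sigma_m\to0\qquad\mbox{\it as}\quad m\to\infty.$$

\noindent{\bf Proof}. By Lemma 4.1, $D_\theta(\mu)$ has a limit
$D_\theta^\infty\in\mathbb Z\cup\{+\infty\}$ as $\mu\to\infty$ along $g$-free
points. The limit does not depend on $g$, since a $g$-free point is $g'$-free for
$g'<g$. We show that it does not depend on $\theta$ either.

Fix $g$ and two values $\theta_0$, $\theta_*$. Let $\mu_0\ge\Lambda(g/2)$ be
$g$-free for $\theta_0$. By (3.2) it remains $g/2$-free while
$|\theta-\theta_0|\le c/\mu_0$, where $c$ depends on $g$ but not on $\theta_0$ or
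$\mu_0$. For these $\theta$ no eigenvalue of either problem equals $\mu_0$, and
all eigenvalues are continuous in $\theta$. So $D_\theta(\mu_0)$ is constant.

Let $\theta_1$ be the point of this interval nearest to $\theta_*$. Choose
$\mu_1\in[\mu_0,\mu_0+1]$ which is $g$-free for $\theta_1$. By Lemma 4.1,
$$D_{\theta_0}(\mu_0)=D_{\theta_1}(\mu_0)\le D_{\theta_1}(\mu_1).$$
We repeat this step. The series $\sum_kc/(\mu_0+k)$ diverges, so $\theta_*$ is
reached after finitely many steps. Thus
$D_{\theta_0}(\mu_0)\le D^\infty_{\theta_*}$, whence
$D^\infty_{\theta_0}\le D^\infty_{\theta_*}$. By symmetry the two limits are
equal.

The domain $\Omega_1$ is smooth. For it (0.2) holds by \cite{Ro}, \cite{Ed}, and
(1.7) holds by Theorem 1.3. Hence $D_1^\infty=0$, and so $D_0^\infty=0$. This
means that $D_0(\mu)=0$ at all large $g$-free points. Therefore, for large $m$
there is no $g$-free point between $\lambda_m$ and $\sigma_m$, and
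$|\lambda_m-\sigma_m|\le3Pg$. Since $g$ is arbitrarily small, the theorem
follows.\hfill$\square$\medskip

{\bf Theorem 4.3}. {\it Let $\Omega$ be admissible.}

{\bf 1}. {\it Both relations (0.4) hold. The eigenfunctions normalized in
$L_2(\Gamma)$ are uniformly bounded in $\overline\Omega$.}

{\bf 2}. {\it If $\Gamma$ has no corners and $\kappa$ is a Rajchman measure, in
particular if the curvature belongs to $L_1(\Gamma)$, then (0.2) holds.}

{\bf 3}. {\it If $\Omega$ is convex and $\Gamma$ is of class $C^1$, then (0.2)
holds if and only if $\kappa$ is a Rajchman measure.}\medskip

\noindent{\bf Proof}. The statements on eigenvalues follow from Theorem 4.2
combined with Theorems 1.2 and 1.3. The bound for eigenfunctions follows from
Theorem 3.1 and the maximum principle.\hfill$\square$\medskip

{\bf Remark 3}. Let $\kappa$ be the ternary Cantor measure of mass $\pi$ on each
half of $[0,L]$. Then $\vartheta(s+L/2)=\vartheta(s)+\pi$, so we obtain a closed
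centrally symmetric convex curve of class $C^{1,\log2/\log3}$. The Cantor measure
is not a Rajchman measure, and (0.2) fails for this domain. Thus the continuous
part of the curvature cannot be dropped from (1.1): the corners alone do not
determine the spectrum up to $o(1)$.\medskip

{\bf Remark 4}. Our proof gives no rate of convergence in (0.3), and it does not
cover cusps. For curvilinear polygons the eigenvalue asymptotics is due to
\cite{LPPS2} and \cite{GMW}. The novelty of Theorem 4.2 is that the curvature may
be an arbitrary finite measure.

\begin{thebibliography}{LPPS2}

\bibitem[Ag]{Ag} M.S. Agranovich, {\it On a mixed Poincar\'e--Steklov type
spectral problem in a Lipschitz domain}, Russ. J. Math. Phys. {\bf 13} (2006),
239--244.

\bibitem[CGGS]{CGGS} B. Colbois, A. Girouard, C. Gordon, D. Sher, {\it Some
recent developments on the Steklov eigenvalue problem}, Rev. Mat. Complut.
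{\bf 37} (2024), 1--161.

\bibitem[Dy]{Dy} E.M. Dyn'kin, {\it The pseudoanalytic extension}, J. Anal. Math.
{\bf 60} (1993), 45--70.

\bibitem[Ed]{Ed} J. Edward, {\it An inverse spectral result for the Neumann
operator on planar domains}, J. Funct. Anal. {\bf 111} (1993), 312--322.

\bibitem[GKLP]{GKLP} A. Girouard, M. Karpukhin, M. Levitin, I. Polterovich,
{\it The Dirichlet-to-Neumann map, the boundary Laplacian, and H\"ormander's
rediscovered manuscript}, J. Spectr. Theory {\bf 12} (2022), 195--225.

\bibitem[GMW]{GMW} J. Galkowski, M. Malagutti, R.P.T. Wang, {\it Scattering for
the Dirichlet-to-Neumann map and the Steklov spectrum}, arXiv:2610.34588.

\bibitem[GP]{GP} A. Girouard, I. Polterovich, {\it Spectral geometry of the
Steklov problem}, J. Spectr. Theory {\bf 7} (2017), 321--359.

\bibitem[GT]{GT} D. Gilbarg, N.S. Trudinger, {\it Elliptic Partial Differential
Equations of Second Order}, Springer, 2001.

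\bibitem[KLP]{KLP} M. Karpukhin, J. Lagac\'e, I. Polterovich, {\it Weyl's law for
the Steklov problem on surfaces with rough boundary}, Arch. Ration. Mech. Anal.
{\bf 247} (2023), paper 77.

\bibitem[LPPS1]{LPPS1} M. Levitin, L. Parnovski, I. Polterovich, D.A. Sher,
{\it Sloshing, Steklov and corners: asymptotics of sloshing eigenvalues},
J. Anal. Math. {\bf 146} (2022), 65--125.

\bibitem[LPPS2]{LPPS2} M. Levitin, L. Parnovski, I. Polterovich, D.A. Sher,
{\it Sloshing, Steklov and corners: asymptotics of Steklov eigenvalues for
curvilinear polygons}, Proc. London Math. Soc. {\bf 125} (2022), 359--487.

\bibitem[Ly]{Ly} R. Lyons, {\it Seventy years of Rajchman measures}, J. Fourier
Anal. Appl., Kahane special issue (1995), 363--377.

\bibitem[Na]{Na} A.I. Nazarov, {\it Exact $L_2$-small ball asymptotics of
Gaussian processes and the spectrum of boundary value problems with
``non-separated'' boundary conditions}, arXiv:0710.1408.

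\bibitem[Pe]{Pe} A.S. Peters, {\it The effect of a floating mat on water waves},
Comm. Pure Appl. Math. {\bf 3} (1950), 319--354.

\bibitem[Ro]{Ro} G.V. Rozenblum, {\it On the asymptotics of the eigenvalues of
certain two-dimensional spectral problems}, Selecta Math. Soviet. {\bf 5} (1986),
233--244.

\bibitem[Ze]{Ze} A. Zettl, {\it Sturm--Liouville Theory}, Math. Surveys Monogr.
{\bf 121}, AMS, 2005.

\end{thebibliography}

\end{document}
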